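\documentclass[reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\bs}[1]{{\boldsymbol #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\title[Reflected Brownian motions in polyhedra]{Reflected Brownian motions in convex polyhedra beyond the semimartingale regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
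We extend to convex polyhedra of any dimension the theorem of Varadhan and Williams on obliquely reflected Brownian motion in a wedge. The directions of reflection are constant on each facet and satisfy a transversality condition. In the orthant, this condition says that the proper principal minors of the reflection matrix do not vanish. The completely-$\mc S$ condition is not assumed. We attach exponents to the faces and prove that the process exists if, and only if, all of them are smaller than $2$. It is then unique in law, and it is the scaling limit of reflected random walks. For symmetrizable reflection matrices the criterion is algebraic.

The proof uses test functions which are constant along the fibres of a projection near each face. It adapts a method devised by Beltr\'an, Choi and Landim for condensing zero-range processes.
\end{abstract}

\maketitle

\section{Introduction}

Brownian motion with oblique reflection on the facets of a polyhedron is the standard continuous model for a random system subject to linear constraints. It describes queueing networks in heavy traffic, gaps between ranked particles, and random walks in cones. We refer to \cite{HR81, W95} for the origins of the subject. The first question is whether the directions of reflection define a process at all.

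In a planar wedge, the answer was given by Varadhan and Williams \cite{VW85}. Let $\alpha$ be the sum of the two angles of reflection, counted positively towards the corner, divided by the angle of the wedge. A process which spends no time at the corner exists if, and only if, $\alpha<2$, and it is then unique. For $1\le\alpha<2$ it is not a semimartingale \cite{W85}. Its paths are studied in \cite{LRZ19}, and a drift is added in \cite{LLR23}.

In higher dimensions the general theory is confined to semimartingales. In the orthant $\bb R^d_+$, one looks for a solution of
\begin{equation}\label{eq:sk}
Z_t \,=\, Z_0+X_t+\mu t+R\,Y_t\,,
\end{equation}
where $X$ is a Brownian motion and each coordinate $Y^i$ is nondecreasing, and constant while $Z^i>0$. By \cite{RW88, TW93}, there is a solution from every point if, and only if, $R$ is completely-$\mc S$, that is, each principal submatrix maps some positive vector to a positive vector. The solution is then unique in law. Sufficient conditions for convex polyhedra are given in \cite{DW95}.

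Outside this class, results are available in special situations. They cover cones which are smooth away from the vertex \cite{KW91}, skew-symmetric data, for which the edges are not visited \cite{W87}, and data with a well-behaved extended Skorokhod map, such as those of generalized processor sharing \cite{R06}. In \cite{FR22, BHJ25} the process is followed until the semimartingale description breaks down. The problem of building a theory of non-semimartingale reflected Brownian motions in higher dimensions is raised in \cite{W95}. See also \cite{KR17}, where a submartingale problem for piecewise smooth domains is formulated and related to stochastic equations.

The difficulty appears at an edge of the octant whose transversal wedge has $1<\alpha<2$. The process hits the edge, and the two pushing terms have infinite variation. In general they also have components along the edge. The test functions of \cite{VW85} are constant near the corner, and functions which are constant near an edge do not see the motion along it.

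Beltr\'an, Choi and Landim \cite{BCL26}, building on \cite{BJL}, met a related difficulty for a diffusion on a simplex whose drift diverges along a vector $\bs v_i$ at the facet $i$. They project onto each face along the span of the corresponding vectors $\bs v_i$. They consider functions which are constant along the fibres of this projection near the face, and they extend the martingale problem, one face at a time, by cutting off with a homogeneous norm map.

In this article, we show that this method applies to oblique reflection. The sign structure of the vectors $\bs v_i$ in \cite{BCL26} is not needed: it is enough that the projections exist. The fibrewise constant functions separate points and do not feel the pushing terms. They therefore give tightness without any bound on these terms, and they determine the motion along each face. We obtain a necessary and sufficient condition for existence, uniqueness in law, and an invariance principle. To our knowledge, no such criterion was known in the orthant of dimension $d\ge3$.

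The analysis at a vertex follows classical lines. Induction on the dimension, and uniqueness through the exit law of a small ball, come from \cite{BP87, KW91, TW93}; see also \cite{CK24}. We replace the Krein--Rutman argument of these works by a Harnack inequality up to the boundary, proved in the manner of Carleson's estimate.

Some questions remain. We do not treat directions which violate the transversality condition; in the orthant they form a set of measure zero, which contains some completely-$\mc S$ matrices. We have no closed formula for the exponents in general, and we do not address pathwise uniqueness.

\section{Model and Main Results}\label{sec2}

Let $S$ be a nonempty finite set, and let
\[
G=\{x\in\bb R^d:\ \ell_i(x)\ge0\ \text{ for all } i\in S\}\,,\qquad \ell_i(x)=\bs n_i\cdot x-c_i\,,\quad |\bs n_i|=1\,,
\]
be a convex polyhedron with nonempty interior $\mathring G$ and no redundant inequality. Set $\ell=\min_i\ell_i$. Fix directions of reflection $\bs v_i$ with $\bs n_i\cdot\bs v_i>0$, a positive definite covariance matrix $\Gamma$, and a drift $\mu\in\bb R^d$. The open ball of center $x$ and radius $r$ is $B(x,r)$.

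\subsection*{Faces and projections}

Let $\ms A(x)=\{i:\ell_i(x)=0\}$. We call \emph{faces} the elements of $\ms F=\{\ms A(x):x\in G\}$. For $A\in\ms F$, let $T_A=\{\bs n_i:i\in A\}^\perp$. The face is a \emph{vertex} if $T_A=\{0\}$. Set $V_A=\bb R^d$ if $A$ is a vertex, and $V_A=\spn\{\bs v_i:i\in A\}$ otherwise. We assume the following throughout.

\smallskip\noindent{\bf Condition (T):} $\bb R^d=V_A\oplus T_A$ for all $A\in\ms F$.\smallskip

In the orthant, with $\bs v_i$ the columns of $R$, this means that the principal submatrices $R_A$, $A\subsetneq S$, are invertible. Condition (T) always holds if $d\le2$. It holds for almost every choice of the directions if $G$ is simple or if $d=3$.

Denote by $\gamma_A$ the projection onto $T_A$ along $V_A$, and let $\pi_A=I-\gamma_A$. Set
\[
G_A=\{y:\ \bs n_i\cdot y\ge0\ \text{ for all }i\in A\}\,,\qquad \mc C_A=G_A\cap V_A\,.
\]
Near a point $x$ with $\ms A(x)=A$, the set $G$ coincides with $x+G_A$, and $G_A=\mc C_A\oplus T_A$. For $A\neq\varnothing$, we call $\mc C_A$ a \emph{transversal cone} of $G$. It is a pointed cone in the space $V_A$, which we equip with the directions $(\bs v_i)_{i\in A}$ and the covariance $\pi_A\Gamma\pi_A^*$. If $B\subset A$ are faces, then $V_B\subset V_A$ and $\pi_B\pi_A=\pi_B$. Hence $G_A$ and $\mc C_A$ satisfy (T), and their transversal cones are the cones $\mc C_B$, $\varnothing\ne B\subset A$. In the orthant, $\mc C_A$ is a copy of $\bb R^A_+$ with the data $R_A$, $\Gamma_A$.

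\subsection*{Martingale problem}

A smooth function $f$ on $G$ is \emph{flat at $x$} if $\nabla f$ is orthogonal to $V_{\ms A(x)}$ on a neighborhood of $x$ in $G$. Denote by $\ms K=\ms K(G)$ the algebra of smooth, compactly supported functions which are flat at every point. Let $Z$ be the coordinate process on $C(\bb R_+,G)$, and let
\[
\mf Lf=\tfrac12\tr(\Gamma\,\nabla^2f)+\mu\cdot\nabla f\,,\qquad M^f_t=f(Z_t)-f(Z_0)-\int_0^t\mf Lf(Z_s)\,ds\,.
\]

\begin{definition}\label{def:rbm}
A probability measure on $C(\bb R_+,G)$ is a \emph{solution} if $M^f$ is a martingale for all $f\in\ms K$. It is \emph{reflecting in} $O\subset G$ if, almost surely, $Z$ spends zero Lebesgue time in $O\cap\partial G$. A \emph{reflected Brownian motion} (RBM) is a solution which is reflecting in $G$.
\end{definition}

The next result expresses this definition in terms of paths.

\begin{proposition}\label{prop:path}
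Let $Z$ be a continuous $G$-valued process which spends zero time in $\partial G$. It is an RBM if, and only if, $Z_t=Z_0+X_t+\mu t+L_t$, where $X$ is a Brownian motion of covariance $\Gamma$ for a filtration to which $Z$ is adapted, and, for all $A\in\ms F$,
\[
L_t-L_s\in V_A\quad\text{whenever }\ms A(Z_u)\subset A\text{ for all }u\in[s,t]\,.
\]
For $A=\{i\}$, these increments are then nonnegative multiples of $\bs v_i$.
\end{proposition}

In the orthant with $R$ invertible, an RBM is thus a solution of \eqref{eq:sk} which spends no time on the boundary, where $Y$ is continuous and $Y^i$ is constant on the intervals on which $Z^i>0$. The process $Y$ may have infinite variation. The processes of \cite{VW85} in convex wedges, and those of \cite{TW93, DW95}, are RBMs in this sense.

\subsection*{The exponent of a cone}

In a pointed cone with vertex $0$, let
\[
\zeta=\inf\{t\ge0:Z_t=0\}\,,\qquad \tau_r=\inf\{t\ge0:|Z_t|\ge r\}\,.
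\]
We define two classes of pointed cones by induction on the dimension. A cone is \emph{admissible} if all its transversal cones of smaller dimension are subcritical. It is \emph{subcritical} if it is admissible and the exponent $\alpha$ of the next theorem is smaller than $2$.

\begin{theorem}\label{thm:exp}
Let $\mc C$ be an admissible cone, and let $\mu=0$. From each $x\in\mc C$ there is a solution reflecting in $\mc C\setminus\{0\}$. The law $\bb P^0_x$ of the stopped path $Z_{\cdot\wedge\zeta}$ is the same for all such solutions. There exist $\alpha\ge0$ and $c>0$ such that
\begin{equation}\label{eq:alpha}
c\,(|x|/r)^\alpha\,\le\,\bb P^0_x[\tau_r<\zeta]\,\le\,c^{-1}(|x|/r)^\alpha\,,\qquad 0<|x|\le r\,.
\end{equation}
For $x\neq0$, the time $\zeta$ is almost surely infinite if $\alpha=0$, and finite if $\alpha>0$. If $\alpha\ge2$, every solution reflecting in $\mc C\setminus\{0\}$ remains at $0$ after $\zeta$.
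\end{theorem}

A half-line has $\alpha=1$. For a wedge, $\alpha$ is the positive part of the Varadhan--Williams parameter. The following is our main result.

\begin{theorem}\label{thm:main}
If all transversal cones of $G$ are subcritical, then for each $x\in G$ there is exactly one RBM $\bb P_x$ starting at $x$. The family $(\bb P_x)$ is weakly continuous in $x$ and strong Markov. Otherwise there is no RBM, whatever the starting point.
\end{theorem}

In particular, existence does not depend on the drift.

\subsection*{Random walks}

Fix $\Lambda\ge1$ and a function $m\colon\bb N\to\bb N$. An \emph{$\epsilon$-walk} with drift $\mu$ is an adapted $G$-valued sequence $(\xi_n)$, not necessarily Markov, with the following properties. Here $\Delta_n=\xi_{n+1}-\xi_n$, and the index $n$ in $\bb E_n$, $\bb P_n$ means conditioning on the past at step $n$.
\begin{enumerate}[leftmargin=1.2cm]
\item[(W1)] $|\Delta_n|\le\Lambda\epsilon$. If $\ell(\xi_n)>\Lambda\epsilon$, the conditional covariance of $\Delta_n$ is within $\Lambda\epsilon^3$ of $\epsilon^2\Gamma$.
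\item[(W2)] $\bb E_n[\Delta_n]-\epsilon^2\mu\in\spn\{\bs v_i:\ell_i(\xi_n)\le\Lambda\epsilon\}$, unless $\xi_n$ is within $\Lambda\epsilon$ of a vertex.
\item[(W3)] If $\epsilon\, m(k)\le1$, then $\bb P_n[\,\ell(\xi_{n+j})\ge k\epsilon\text{ for some }0\le j\le m(k)\,]\ge1/m(k)$.
\end{enumerate}
The last condition excludes microscopic traps at the boundary. Let $Z^\epsilon_t=\xi_{\lfloor t/\epsilon^2\rfloor}$.

\begin{theorem}\label{thm:ip}
Assume that all transversal cones of $G$ are subcritical. For any family of $\epsilon$-walks with fixed $\Lambda$, $m$, $\mu$, whose starting points converge to $x$, the law of $Z^\epsilon$ converges to $\bb P_x$ in the Skorohod topology as $\epsilon\to0$.
\end{theorem}

\subsection*{An algebraic criterion}

A symmetric matrix $H$ is \emph{copositive} if $y\cdot Hy\ge0$ for all vectors $y$ with nonnegative entries.

\begin{theorem}\label{thm:alg}
Let $G=\bb R^d_+$. Assume that all principal minors of $R$ are nonzero, and that $Q=RD$ is symmetric for some invertible diagonal matrix $D$. The RBM exists if, and only if, there is no nonempty $A\subset S$ for which one of the two matrices $H=\pm Q_A^{-1}$ is copositive and satisfies $\tr(\Gamma_AH)\le0$.
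\end{theorem}

Such a matrix $D$ exists if $R$ is symmetric, or tridiagonal with nonzero entries next to the diagonal.

\begin{remark}\rm
Let $R_{ii}=\Gamma_{ii}=1$, and $R_{ij}=-b$, $\Gamma_{ij}=\rho$ for $i\ne j$, where $b>0$ and $1/b\notin\bb N$. Set $k=\lfloor1/b\rfloor+2$. The matrix $R$ is completely-$\mc S$ only for $d<k$. If $|A|=j$,
\[
(1+b)\,y\cdot R_A^{-1}y=|y|^2-\frac{b}{b(j-1)-1}\Big(\sum_iy_i\Big)^2.
\]
This form is positive definite for $j<k$. On the orthant, it is nonpositive for $j=k$ and changes sign for $j>k$. Hence, for every $d\ge k$, the RBM exists exactly when $(k-1)\rho>\lfloor1/b\rfloor-1/b$. With independent noises it exists for all these $b$, in every dimension.
\end{remark}

\noindent{\bf Organization:} Section \ref{sec:norm} constructs flat functions. Section \ref{sec:ext} enlarges the domain and proves Proposition \ref{prop:path}. Section \ref{sec:loc} reduces the problem to the transversal cones, and Section \ref{sec:cone} treats the vertex of a cone. The remaining theorems are proved in Section \ref{sec:final}. The appendix contains a geometric lemma and the construction of $\epsilon$-walks.

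\section{A norm map and cutoff functions}\label{sec:norm}

Fix a smooth function $\chi\colon\bb R_+\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The first assertion below is the counterpart of the norm map of \cite{BJL, BCL26}.

\begin{lemma}\label{lem:J}
\textup{(a)} On every pointed cone $\mc C$ satisfying \textup{(T)} there is a function $J$, positively homogeneous of degree one, which is smooth, positive and flat on $\mc C\setminus\{0\}$.

\textup{(b)} For each $A\in\ms F$ there is $\phi_A\in\ms K(G_A)$, with values in $[0,1]$, which equals $1$ on $\{|y|\le1\}$.
\end{lemma}

\begin{proof}
We first show that (a) for $\mc C_A$ implies (b) for $A$. Let $J_A$ be the norm map of $\mc C_A$, with $J_\varnothing=0$. For $s$ large, set
\[
\phi_A(y)=\chi\big(J_A(\pi_Ay)/s\big)\,\chi\big(|\gamma_Ay|/s\big)\,.
\]
The second factor is flat because $V_B\subset V_A=\ker\gamma_A$ for $B\subset A$. The first one is constant near $T_A$, and it is flat elsewhere because $\pi_A$ is the identity on $V_B$. This gives (b). If $\ms A(x)=A$ and $\varrho$ is small, it follows that
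\begin{equation}\label{eq:bump}
\phi_{x,\varrho}:=\phi_A\big((\,\cdot-x)/\varrho\big)\in\ms K(G)\,.
\end{equation}

We prove (a) by induction on the dimension. The transversal cone at a point $x\ne0$ of $\partial\mc C$ has smaller dimension, so the functions \eqref{eq:bump} exist at all $x\neq0$. A finite sum $\Phi$ of them is positive on $\mc C\cap\{|x|=1\}$ and vanishes near $0$. Define
\[
J(x)=\int_0^\infty\Phi(x/t)\,dt\,.
\]
This function is homogeneous, and positive off the vertex. Near a point $x\ne0$, only a compact interval of values $t>0$ contributes, so $J$ is smooth. Since $\ms A(x/t)=\ms A(x)$, compactness also shows that $J$ is flat at $x$.
\end{proof}

From functions $\phi_1,\dots,\phi_n$ of the form \eqref{eq:bump} we obtain the functions $\phi_j\prod_{i<j}(1-\phi_i)\in\ms K$. Hence $\ms K$ contains partitions of unity subordinate to any open cover of a compact set. In particular, $M^f$ is a local martingale for every smooth flat $f$, and this remains true locally, while $Z$ stays in an open set where $f$ is flat. Since $\ms K$ is an algebra,
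\begin{equation}\label{eq:bracket}
\langle M^f,M^g\rangle_t=\int_0^t(\nabla f\cdot\Gamma\nabla g)(Z_s)\,ds\,.
\end{equation}

Fix $f\in\ms K$. By compactness, there is $\delta>0$ such that $\bs v_i\cdot\nabla f=0$ on $G\cap\{\ell_i\le\delta\}$ for all $i$, and $f$ is constant within distance $\delta$ of each vertex. By Taylor's formula, (W1) and (W2), there is a compact set $N\subset G$ containing no vertex such that, for small $\epsilon$,
\begin{equation}\label{eq:taylor}
\big|\,\epsilon^{-2}\,\bb E_n[f(\xi_{n+1})-f(\xi_n)]-\mf Lf(\xi_n)\,\big|\,\le\, C\epsilon+C\,\ind\{\xi_n\in N,\ \ell(\xi_n)\le\Lambda\epsilon\}\,.
\end{equation}

\begin{lemma}\label{lem:exit}
Let $\mu$ range over a bounded set. For each $\delta>0$ there is $C_\delta$ such that every solution satisfies
\[
\bb P\Big[\sup_{t\le h}|Z_t-Z_0|\ge\delta\Big]\le C_\delta\,h\,,\qquad h>0\,.
\]
Given $\Lambda$, the same holds for all $\epsilon$-walks with $\epsilon$ small enough.
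\end{lemma}

\begin{proof}
We may assume that $Z_0=x$. Choose $\lambda$ so that all $\phi_A$ are supported in $B(0,\lambda-1)$. Apply Lemma \ref{lem:geo}, with $r$ so small that $(\lambda+1)\varrho<\delta$ for all possible $\varrho$. The function $f=\phi_{x^0,\varrho}$ belongs to $\ms K$, equals $1$ at $x$, and vanishes outside $B(x,\delta)$. On its support, $\ell_j\ge\varrho$ for $j\notin\ms A(x^0)$. Up to translations, only finitely many functions $f$ occur. Thus $\mf Lf$ and the constants in \eqref{eq:taylor} are bounded uniformly in $x$. Optional stopping at the exit time of $B(x,\delta)$ completes the proof.
\end{proof}

\section{Extension of the martingale problem}\label{sec:ext}

Let $\ms D$ be the algebra of smooth functions on $G$ such that $\nabla f(x)\perp V_{\ms A(x)}$ for each $x$. The condition is now imposed at the point, and not on a neighborhood. Set
\[
\mf L^{\mc E}f(x)=\tfrac12\tr\big(\gamma_A\Gamma\gamma_A^*\,\nabla^2f(x)\big)+\mu\cdot\nabla f(x)\,,\qquad A=\ms A(x)\,.
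\]
This equals $\mf Lf(x)$ if $x\in\mathring G$, or if $f$ is flat at $x$. The next result and its proof transpose the extension theorem of \cite[Sections 4--6]{BCL26}.

\begin{proposition}\label{prop:ext}
For every solution and every $f\in\ms D$, the process $f(Z_t)-\int_0^t\mf L^{\mc E}f(Z_s)\,ds$ is a local martingale.
\end{proposition}

\begin{proof}
It suffices to obtain a martingale when $f$ has compact support. We use induction on the maximum $k$ of $|\ms A(x)|$ over this support. If $k=0$, then $f\in\ms K$.

Let $k\geq1$. By a partition of unity, we may assume that $f$ is supported in a small ball around a point $x^0$, where $A=\ms A(x^0)$ has $k$ elements. Let $\phi\in\ms K$ equal $1$ on the support of $f$ and be supported near $x^0$. Write
\[
y=\pi_A(x-x^0)\,,\qquad f_0(x)=f\big(x^0+\gamma_A(x-x^0)\big)\,,\qquad g=\phi\,(f-f_0)\,.
\]
Then $f=\phi f_0+g$, with $\phi f_0\in\ms K$ and $g\in\ms D$. Both $g$ and $\nabla g$ vanish on $\{y=0\}$, so $|g|\le C|y|^2$ and $|\nabla g|\le C|y|$.

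The function $g_\delta=[1-\chi(J_A(y)/\delta)]\,g$ belongs to $\ms D$ and vanishes near $\{y=0\}$, so the induction hypothesis applies to it. The $j$-th derivatives of the cutoff are $O(\delta^{-j})$ and are supported in $\{|y|\le C\delta\}$. Hence $g_\delta$ is bounded in $C^2$, uniformly in $\delta\le1$. As $\delta\to0$, $g_\delta\to g$ uniformly. Moreover, $\mf L^{\mc E}g_\delta\to\mf L^{\mc E}g$ boundedly and pointwise, since $\mf L^{\mc E}g=0$ on $\{y=0\}$. The martingale property passes to the limit.
\end{proof}

\begin{lemma}\label{lem:noise}
Under an RBM there is an adapted Brownian motion $X$ of covariance $\Gamma$, called the noise of $Z$, such that $M^f=\int\nabla f(Z)\cdot dX$ for all smooth flat $f$. For any $\mu$, $\mu'$ and $x$, the RBMs from $x$ with drift $\mu$ are in bijection with those with drift $\mu'$.
\end{lemma}

\begin{proof}
Take nonnegative $\psi_k\in C_c^\infty(\mathring G)$ increasing to $1$ on $\mathring G$, and $f_k\in C^\infty_c(\mathring G;\bb R^d)$ equal to the identity near the support of $\psi_k$. Since $Z$ spends no time in $\partial G$, \eqref{eq:bracket} shows that the martingales $\int\psi_k(Z)\,dM^{f_k}$ converge in $L^2$ to a continuous martingale $X$ with bracket $t\Gamma$. It also shows that $M^f-\int\nabla f(Z)\cdot dX$ has zero bracket.

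Let $\Gamma\theta=\mu'-\mu$. By Girsanov's theorem, the densities $\exp(\theta\cdot X_t-t\,\theta\cdot\Gamma\theta/2)$ define an RBM with drift $\mu'$ and noise $X_t-t\Gamma\theta$. The same operation with $-\theta$ is the inverse map.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:path}]
Let $Z$ be an RBM with noise $X$. The coordinates of $\gamma_A$ are flat on the relatively open set $\{x:\ms A(x)\subset A\}$. By Lemma \ref{lem:noise} and a cutoff, $\gamma_AL$ is constant while $Z$ stays in this set. For $A=\{i\}$, use the functions $\theta_k\circ\ell_i$, where $\theta_k$ is smooth and convex, vanishes near $0$, and $\theta_k'\uparrow1$ on $(0,\infty)$. Their second-order terms are nonnegative. Letting $k\to\infty$, we find that $\bs n_i\cdot L$ is nondecreasing on these intervals.

Conversely, let $f\in\ms K$. Near a point $x^0$ with $\ms A(x^0)=A$, we have $f(x)=f(x^0+\gamma_A(x-x^0))$. While $Z$ stays there, $\gamma_AZ$ has the increments of $\gamma_A(X_t+\mu t)$. It\^o's formula, applied between the successive exit times of such neighborhoods, gives $M^f=\int\nabla f(Z)\cdot dX$.
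\end{proof}

\section{Reduction to the transversal cones}\label{sec:loc}

We use two standard facts on martingale problems \cite[Section 6.1]{SV79}. The conditional law of a solution after a stopping time is almost surely a solution. A stopped solution, continued by a measurable family of solutions, is a solution. Both operations preserve the property of spending no time in a given set.

A solution is a Brownian motion while it stays in $\mathring G$. In particular, an RBM visits each ball contained in $\mathring G$ with positive probability.

\begin{definition}\label{def:reg}
A pointed cone is \emph{regular} if each of its transversal cones, itself included, has the following properties.
\begin{enumerate}[leftmargin=1.2cm]
\item[\textup{(R1)}] For $\mu=0$, there is at most one RBM from each point.
\item[\textup{(R2)}] There is $\beta<2$ and, for all $\Lambda$ and $m$, a constant $C$ such that every $\epsilon$-walk with drift $\mu$ satisfies
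\[
\bb E\int_0^{\tau_r}\ind\{|Z^\epsilon_t|\le a\}\,dt\,\le\, C\,a^{2-\beta}r^\beta\qquad\text{if }\ \epsilon\le a\le r\le\frac1{C(1+|\mu|)}\,\cdot
\]
\end{enumerate}
\end{definition}

In this section we assume that $\mc C_A$ is regular for every nonempty face $A$ which is not a vertex. Let $O$ be the set obtained by removing from $G$ the vertices whose cone is not regular.

\begin{lemma}\label{lem:limit}
Consider $\epsilon_n$-walks $Z^n$ with fixed $\Lambda$, $m$, drifts $\mu_n\to\mu$ and starting points $x_n\to x$, where $\epsilon_n\to0$. Their laws are tight. Every limit point is a solution from $x$, with drift $\mu$, reflecting in $O$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:exit}, applied after stopping times, gives tightness by Aldous' criterion. By (W1), limit points have continuous paths.

Fix $x^0\in O\cap\partial G$, and let $A=\ms A(x^0)$, $Y^n=\pi_A(Z^n-x^0)$. For $r$ small, call a cycle the time from an entrance of $Z^n$ in $B(x^0,r)$ to its next exit from $B(x^0,2r)$. Follow $Y^n$ during one cycle, and continue it with the walk of Lemma \ref{lem:walk} in $\mc C_A$. The result is an $\epsilon_n$-walk in $\mc C_A$, with drift $\pi_A\mu_n$ and parameters independent of $n$. By (R2), the expected time spent in $\{|Y^n|\le a\}$ during the cycle is at most $Ca^{2-\beta}$, for $a$ small and $n$ large.

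The number of cycles before a fixed time is tight. Letting $n\to\infty$ and then $a\to0$, we see that a limit point spends no time in $B(x^0,r)\cap(x^0+T_A)$. Countably many such sets cover $O\cap\partial G$.

The compact set $N$ in \eqref{eq:taylor} is contained in $O$. The time integral of the error in \eqref{eq:taylor} therefore tends to $0$ in $L^1$, and the limit point is a solution.
\end{proof}

\begin{lemma}\label{lem:prod}
If $\mc C_A$ is regular, there is exactly one RBM in $G_A$ from each point. Its law is continuous in the starting point.
\end{lemma}

\begin{proof}
Existence follows from Lemmata \ref{lem:walk} and \ref{lem:limit}, applied to $G_A$. For uniqueness we may take $\mu=0$, by Lemma \ref{lem:noise}. Let $Z$ be an RBM with noise $X$.

If $f\in\ms K(\mc C_A)$, then $f\circ\pi_A$ is flat. Hence $Y=\pi_AZ$ is an RBM in $\mc C_A$, and its law is determined by (R1). Its noise is $\pi_AX$. By the construction in Lemma \ref{lem:noise}, $\pi_AX$ is a measurable function of $Y$, and this function depends only on the law of $Y$.

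Write $\gamma_AX=\Theta\pi_AX+W$, where $\Theta$ is a linear map and $W$ is a Brownian motion with $\langle W,\pi_AX\rangle=0$. We claim that $W$ is independent of $Y$; compare \cite{C02}. Let $h$ be a deterministic step function with compact support, and tilt the measure by the stochastic exponential of $\int h\cdot dW$. The processes $M^{f\circ\pi_A}$ remain martingales, so $Y$ remains an RBM. By (R1), its law is unchanged. As $h$ is arbitrary, the claim follows. Since $Z=Y+\gamma_AZ_0+\Theta\pi_AX+W$, the law of $Z$ is determined.

By uniqueness and Lemma \ref{lem:limit}, the walks of Lemma \ref{lem:walk} converge to the RBM from $x$ whenever their starting points tend to $x$. A diagonal argument gives continuity in $x$.
\end{proof}

\begin{lemma}\label{lem:local}
All solutions from $x$ which are reflecting in $O$ have the same law up to the exit time of $O$. This law is measurable in $x$.
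\end{lemma}

\begin{proof}
This is the localization argument of \cite[Section 6.6]{SV79}. Take a locally finite cover of $O$ by balls $B(x_j,r_j)$ such that, within $B(x_j,3r_j)$, the sets $G$, $O$ and $x_j+G_{\ms A(x_j)}$ coincide. Stop a solution started in $B(x_j,r_j)$ when it leaves $B(x_j,2r_j)$, and continue it by the RBM in $x_j+G_{\ms A(x_j)}$. The cutoff functions of Section \ref{sec:norm} show that the result is an RBM in that set. By Lemma \ref{lem:prod}, the stopped law is determined, and measurable in the starting point.

Iterate this step by conditioning. A compact subset of $O$ meets finitely many balls. As paths are continuous, the successive exit times cannot accumulate before $Z$ leaves $O$.
\end{proof}

\section{Proof of Theorem \ref{thm:exp}}\label{sec:cone}

We prove the theorem together with the next result, by induction on the dimension.

\begin{proposition}\label{prop:reg}
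Every subcritical cone is regular.
\end{proposition}

Fix an admissible cone $\mc C$. Solutions have zero drift in this section. By the induction hypothesis, which is void for a half-line, Section \ref{sec:loc} applies on $\mc C\setminus\{0\}$. Lemmata \ref{lem:walk}, \ref{lem:limit} and \ref{lem:local} give the existence and uniqueness of $\bb P^0_x$. By uniqueness, this family is strong Markov and invariant under Brownian scaling. More generally, after a finite stopping time $\sigma$, any solution reflecting in $\mc C\setminus\{0\}$ follows $\bb P^0_{Z_\sigma}$ until it hits the vertex.

\subsection{A Harnack inequality}

Fix a unit vector $\bs e$ and $0<\kappa<1/2$ such that $B(\bs e,2\kappa)\subset\mc C$. By convexity, $B(x+r\bs e,2\kappa r)\subset\mc C$ for all $x\in\mc C$, $r>0$.

\begin{lemma}\label{lem:cork}
There exist $c>0$ and $0<r_1<1/6$ with the following property. If $1/2\le|x|\le3/2$ and $r\le r_1$, then, with $\bb P^0_x$-probability at least $c$, the process enters $B(x+r\bs e,\kappa r)$ before time $r^2$ and before leaving $B(x,3r)$.
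\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:geo} with $\lambda=6$, and let $A=\ms A(x^0)$. If $r_1$ is small, $x^0\ne0$. As in the proof of Lemma \ref{lem:local}, until it leaves $B(x,3r)$ the process is the RBM in $x^0+G_A$. By translation and scaling, it suffices to consider the RBM in $G_A$, with $r=1$ and $x$ in a fixed compact set.

The event is open in the pair formed by $x$ and the path. By Lemma \ref{lem:prod}, its probability is lower semicontinuous in $x$. It is positive, because the process visits the interior at arbitrarily small times and moves there as a Brownian motion. It is therefore bounded below on the compact set.
\end{proof}

\begin{lemma}\label{lem:harnack}
There is $C_0$ such that, for every bounded measurable $\varphi\ge0$, the function $h(x)=\bb E^0_x[\varphi(Z_{\tau_2});\tau_2<\zeta]$ satisfies
\[
\sup_{|x|=1}h(x)\,\le\, C_0\inf_{|x|=1}h(x)\,.
\]
\end{lemma}

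\begin{proof}
The function $h$ is bounded, and $\mf Lh=0$ in $\mathring{\mc C}\cap B(0,2)$. Let $x$, $r$ be as in Lemma \ref{lem:cork}, and let $\bar h$ be the supremum of $h$ on the closed ball of center $x$ and radius $3r$. Apply the strong Markov property, Lemma \ref{lem:cork} and the interior Harnack inequality to $h$ and to $\bar h-h$. For some $c\in(0,1)$, this gives
\begin{equation}\label{eq:two}
c\,h(x+r\bs e)\,\le\, h(x)\,\le\,(1-c)\,\bar h+c\,h(x+r\bs e)\,.
\end{equation}
The points $x+r_1\bs e$ lie in a compact subset of $\mathring{\mc C}\cap B(0,2)$, so $h(x+r_1\bs e)$ is comparable to $h(\bs e)$. By \eqref{eq:two}, $h\ge c'h(\bs e)$ on the unit sphere.

A chain of balls along the ray $x+s\bs e$, $r\le s\le r_1$, gives $h(x+r\bs e)\le Cr^{-p}h(\bs e)$ for some $p>0$. Let $w(x)=1/2-||x|-1|$, and let $h^*<\infty$ be the supremum of $w^ph$ on $\{w>0\}$. The upper bound in \eqref{eq:two}, with $r=\delta w(x)$, yields
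\[
h^*\,\le\,(1-c)(1-3\delta)^{-p}\,h^*+C\delta^{-p}h(\bs e)\,.
\]
Choosing $\delta$ small, we obtain $h^*\le C'h(\bs e)$.
\end{proof}

Let $p_n=\bb P^0_{\bs e}[\tau_{2^n}<\zeta]\in(0,1]$. By the strong Markov property, scaling and Lemma \ref{lem:harnack},
\[
C_0^{-1}p_np_k\le p_{n+k}\le C_0\,p_np_k\,,\qquad n,k\ge1\,.
\]
Apply the subadditive lemma to $\log(C_0p_n)$ and to $\log(C_0/p_n)$. It gives $\alpha\in[0,\infty)$ such that $C_0^{-1}\le2^{\alpha n}p_n\le C_0$. Lemma \ref{lem:harnack}, scaling and monotonicity in $r$ now yield \eqref{eq:alpha}.

For a continuous function $\varphi$ on $\mc C\cap\{|x|=1\}$, let $h_\varphi(x)=\bb E^0_x[\varphi(Z_{\tau_1});\tau_1<\zeta]$.

\begin{lemma}\label{lem:ratio}
There is a probability measure $\nu$ on $\mc C\cap\{|x|=1\}$ such that $h_\varphi(x)/h_1(x)\to\nu(\varphi)$ as $x\to0$, for all continuous $\varphi$.
\end{lemma}

\begin{proof}
Let $a_k$ and $b_k$ be the infimum and the supremum of the ratio on the sphere of radius $2^{-k}$. By the strong Markov property, the ratio lies in $[a_k,b_k]$ inside this sphere. Lemma \ref{lem:harnack}, rescaled and applied to $h_\varphi-a_kh_1$ and to $h_1$, gives $b_{k+1}-a_k\le C_0^2(a_{k+1}-a_k)$. Hence $b_{k+1}-a_{k+1}\le(1-C_0^{-2})(b_k-a_k)$. The limit exists, and it is a positive linear functional of $\varphi$ which equals $1$ at $\varphi=1$.
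\end{proof}

\subsection{Hitting the vertex and absorption}

Suppose that $\alpha=0$, and let $\sigma_a$ be the hitting time of $\{|x|\le a\}$. By \eqref{eq:alpha}, for $a<|x|<r$,
\[
c\,\bb P^0_x[\zeta<\tau_r]\le\bb P^0_x[\sigma_a<\tau_r<\zeta]\,.
\]
The right-hand side vanishes as $a\to0$. Since $r$ is arbitrary, $\zeta=\infty$ almost surely.

Suppose that $\alpha>0$. By \eqref{eq:alpha}, there is $a>0$ such that, from $B(0,a)$, the stopped process never reaches the shell $\{1/2\le|x|\le1\}$ with probability at least $1/2$. From the shell, it enters $B(0,a)$ before time $2$ with a probability bounded below. This follows from Lemma \ref{lem:cork} and the Brownian behavior in the interior. By the strong Markov property, the expected total time spent in the shell is bounded. Scaling and summing over dyadic shells, we get $\bb E^0_x[\zeta\wedge\tau_r]\le Cr^2$. Thus
\begin{equation}\label{eq:hit}
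\bb P^0_x[\zeta>t]\,\le\, C(|x|/r)^\alpha+Cr^2/t\,,\qquad r\ge|x|\,,\ t>0\,,
\end{equation}
and $\zeta<\infty$ almost surely.

Consider now a solution from $0$, reflecting in $\mc C\setminus\{0\}$, and fix $a=2^{-n}$, $n\ge1$. Let $s_1=\tau_a$. Let $s_j'$ be the first time after $s_j$ at which $|Z|\in\{0,1\}$, and $s_{j+1}$ the first time after $s'_j$ at which $|Z|=a$. By continuity, if $\tau_1<\infty$, then $\tau_1=s'_j$ for exactly one $j$ with $s_j<\tau_1$. Therefore,
\begin{equation}\label{eq:cycles}
\bb E[\varphi(Z_{\tau_1});\tau_1<\infty]=\sum_{j\ge1}\bb E[h_\varphi(Z_{s_j});s_j<\tau_1]\,.
\end{equation}

\begin{lemma}\label{lem:abs}
If $\alpha\ge2$, such a solution remains at $0$. If $\alpha=2$, then $\bb E^0_x[\zeta]=\infty$ for $x\neq0$.
\end{lemma}

\begin{proof}
Let $|x|=2^{-n}$ and $1\le k\le n$. By Lemma \ref{lem:exit} and scaling, there is $t_0\in(0,1)$ such that, after $\tau_{2^{-k}}$, the process moves by less than $2^{-k-1}$ during a time $t_04^{-k}$ with conditional probability at least $1/2$. These time intervals are disjoint and precede $\zeta\wedge\tau_1$. Their total length is at most $1$. By \eqref{eq:alpha}, as $\alpha\geq2$,
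\begin{equation}\label{eq:slow}
\bb E^0_x\big[1-e^{-(\zeta\wedge\tau_1)}\big]\,\ge\, c\sum_{k=1}^n4^{-k}\,2^{-\alpha(n-k)}\,\ge\, c'\,n\,h_1(x)\,.
\end{equation}
For the solution from $0$, the decomposition into cycles then gives
\[
\bb E[e^{-\tau_1}]\le\sum_j\bb E[e^{-s_j}h_1(Z_{s_j});s_j<\tau_1]\le\frac1{c'n}\sum_j\bb E[e^{-s_j}-e^{-s'_j};s_j<\tau_1]\le\frac1{c'n}\,\cdot
\]
Thus $\tau_1=\infty$ almost surely. By scaling, the same holds for every $\tau_r$. If $\alpha=2$, \eqref{eq:slow} and scaling give $\bb E^0_x[\zeta]\ge c\,n\,|x|^2$ for all $x$ and $n$.
\end{proof}

Conditioning at time $\zeta$ gives the last assertion of Theorem \ref{thm:exp}. It remains to close the induction.

\subsection{Proof of Proposition \ref{prop:reg}}

Fix $\alpha<\beta<2$. By \eqref{eq:alpha}, there is $K\ge2$ such that
\begin{equation}\label{eq:K}
\bb P^0_x[\tau_{2K}<\zeta]>K^{-\beta}\qquad\text{for }1\le|x|\le K\,.
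\end{equation}
For $M\in\bb N$, let $E_M$ be the event that there is $t\le M$ with $|Z_t|\ge K$ and $\inf_{s\le t}|Z_s|\ge1/M$.

\smallskip\noindent{\bf Step 1: Crossing one scale.} Fix $\Lambda$ and $m$. We claim that there is $M$ such that
\begin{equation}\label{eq:cross}
\bb P[E_M]\ge K^{-\beta}
\end{equation}
for all $\epsilon$-walks with $\epsilon\le1/M$, $|\mu|\le1/M$ and $1\le|\xi_0|\le K$.

Otherwise, take a counterexample for each $M$. By Lemma \ref{lem:limit}, a subsequence converges to a solution with zero drift, reflecting in $\mc C\setminus\{0\}$. Let $E'_M$ be the open event defined as $E_M$, but with strict inequalities. By \eqref{eq:K}, the limit gives probability larger than $K^{-\beta}$ to $E'_{M_0}$ for some $M_0$. Since $E'_{M_0}\subset E_M$ for $M\ge M_0$, this contradicts the portmanteau theorem.

The event $E_M$ is closed under locally uniform convergence to a continuous path, and it depends only on the path before $\zeta$. Passing to the limit along the walks of Lemma \ref{lem:walk}, we also obtain \eqref{eq:cross}, for some $M$, under all $\bb P^0_x$ with $1\le|x|\le K$.

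\smallskip\noindent{\bf Step 2: Property (R2).} Fix $\epsilon\le a$ and $\mu$. Let $U(r)$ be the supremum of the expectation in (R2) over all $\epsilon$-walks with the given parameters. By (W3), $U(M\epsilon)\le C\epsilon^2$ if $\epsilon\,m(M)\le1$.

Suppose that $M\epsilon\le r\le1$ and $r|\mu|\le1/M$. Then $\xi/r$ is an $(\epsilon/r)$-walk with drift $r\mu$ and the same $\Lambda$, $m$. Divide the time before $\tau_{Kr}$ into rounds. In each round, first wait until $|Z^\epsilon|\ge r$. Then follow the walk for a time $Mr^2$, stopping earlier if $|Z^\epsilon|$ leaves $[r/M,Kr)$. By Step 1, each round reaches the radius $Kr$ with conditional probability at least $K^{-\beta}$. If $r>Ma$, its second part spends no time in $\{|x|\le a\}$. Hence
\[
U(Kr)\,\le\, K^\beta\big[\,U(r)+Mr^2\,\ind\{r\le Ma\}\,\big]\,.
\]
Divide by $(Kr)^\beta$, and sum over the scales $r=K^jM\epsilon$. Since $\beta<2$, we get $U(r)\le Ca^{2-\beta}r^\beta$ along these scales. As $U$ is nondecreasing, (R2) follows.

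\smallskip\noindent{\bf Step 3: An RBM leaves every ball.} Fix $a>0$, and let $U'(r)$ be the supremum over all RBMs of $\bb E\int_0^{\tau_r}\ind\{|Z_t|\ge a\}\,dt$. Clearly $U'(a)=0$. The same rounds give $U'(Kr)\le K^\beta[U'(r)+Mr^2]$. Thus $U'(r)\le Cr^2$, with $C$ independent of $a$. An RBM spends no time at the vertex, so letting $a\to0$ yields $\bb E[\tau_r]\le Cr^2$.

\smallskip\noindent{\bf Step 4: Property (R1).} Consider an RBM from $0$. By Step 3, the sum in \eqref{eq:cycles} equals $1$ for $\varphi=1$. Let $a\to0$ in \eqref{eq:cycles}. By Lemma \ref{lem:ratio}, $Z_{\tau_1}$ has law $\nu$. By scaling, so does $Z_{\tau_r}/r$ for all $r>0$.

Take now an RBM from any point $x$. Remove from its path the interval from the first visit to $0$ to the next time at which $|Z|=r$. Do the same from the next visit to $0$, and so on. Call $Z^{(r)}$ the remaining path. By conditioning at the endpoints of these intervals, $Z^{(r)}$ consists of a path of law $\bb P^0_x$ up to $\zeta$, followed by independent paths of law $\int\bb P^0_{ry}\,\nu(dy)$, each up to $\zeta$. Its law is thus the same for all RBMs from $x$.

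The time removed before $t$ is at most $\int_0^t\ind\{|Z_s|\le r\}\,ds$, which tends to $0$ with $r$. Hence $Z^{(r)}_t\to Z_t$ almost surely for all $t$. This determines the finite-dimensional distributions of $Z$. \qed

\section{Proof of Theorems \ref{thm:main}, \ref{thm:ip} and \ref{thm:alg}}\label{sec:final}

\subsection*{Existence, uniqueness and convergence}

Assume that all transversal cones of $G$ are subcritical. By Proposition \ref{prop:reg}, Section \ref{sec:loc} applies with $O=G$. Lemmata \ref{lem:walk} and \ref{lem:limit} give an RBM from each point, and Lemma \ref{lem:local} shows that it is unique. Theorem \ref{thm:ip} then follows from Lemma \ref{lem:limit}. Continuity in $x$ follows by a diagonal argument, as in Lemma \ref{lem:prod}. The strong Markov property follows from uniqueness by conditioning.

\subsection*{Non-existence}

Suppose that some transversal cone is not subcritical, and choose such a cone $\mc C_A$ with $A$ minimal. It is admissible, and $\alpha\ge2$. Assume that an RBM exists. By Lemma \ref{lem:noise}, we may take $\mu=0$.

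Fix $x^0$ with $\ms A(x^0)=A$. The RBM visits every interior ball with positive probability. By conditioning, there are RBMs from points $x$ arbitrarily close to $x^0$. Take $\delta$ such that $G$ and $x^0+G_A$ coincide on $B(x^0,3\delta)$, and let $\sigma$ be the exit time of $B(x^0,2\delta)$. By Lemma \ref{lem:exit}, there is $t>0$ such that $\bb P[\sigma\le2t]\le1/4$ whenever $|x-x^0|<\delta$.

Follow $Y=\pi_A(Z-x^0)$ up to $\sigma$, and continue it with $\bb P^0$. This is a solution in $\mc C_A$, reflecting off the vertex. By \eqref{eq:hit}, if $x$ is close enough to $x^0$, it hits $0$ by time $t$ with probability at least $3/4$. By Theorem \ref{thm:exp}, it then remains there. With probability at least $1/2$, the process $Z$ therefore spends the interval $[t,2t]$ in $\partial G$. This contradiction completes the proof of Theorem \ref{thm:main}. \qed

\subsection*{The symmetrizable case}

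Call $A$ \emph{trapping} if it has the property excluded in Theorem \ref{thm:alg}. By Theorem \ref{thm:main} and induction on $|A|$, it suffices to show that an admissible cone $\mc C_A=\bb R^A_+$ has $\alpha\ge2$ if, and only if, $A$ is trapping.

Let $H=\pm Q_A^{-1}$, $q(y)=y\cdot Hy$ and $\theta=\tr(\Gamma_AH)$. Since $HR_A=\pm D_A^{-1}$, we have $\bs v_i\cdot\nabla q(y)=\pm2y_i/D_{ii}$. Thus $q\in\ms D$. By Proposition \ref{prop:ext}, $q(Z_t)-\theta t$ is a local martingale under any RBM with zero drift, and under $\bb P^0_y$ up to $\zeta$.

Suppose that $A$ is trapping, and choose the sign so that $q\ge0$ and $\theta\le0$. If $\alpha<2$, there is an RBM from $0$. Then $q(Z)$ is a nonnegative local supermartingale starting at $0$, so it vanishes. This is impossible, because the RBM visits every interior ball with positive probability and $q\not\equiv0$. Hence $\alpha\ge2$.

Conversely, suppose that $\alpha\ge2$, and choose the sign so that $\theta\le0$. Since $\bb E^0_y[\zeta\wedge\tau_r]<\infty$, optional stopping gives
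\[
q(y)=r^2h_q(y/r)+|\theta|\,\bb E^0_y[\zeta\wedge\tau_r]\,,\qquad 0<|y|<r\,.
\]
If $\alpha>2$, the first term vanishes as $r\to\infty$, by \eqref{eq:alpha}. Hence $q\ge0$. If $\alpha=2$, the first term is bounded, and Lemma \ref{lem:abs} forces $\theta=0$. We may then choose the sign so that $\nu(q)\ge0$. By Lemma \ref{lem:ratio},
\[
q(y)=r^2h_1(y/r)\,[\nu(q)+o(1)]\qquad\text{as }r\to\infty\,.
\]
The prefactor is bounded, so $q\ge0$. In both cases $A$ is trapping. \qed

\appendix

\section{Local structure of a polyhedron}

\begin{lemma}\label{lem:geo}
For each $\lambda\ge1$ there exist $\lambda_1\ge1$ and $r_0>0$ with the following property. For all $x\in G$ and $r\le r_0$, there are $x^0\in G$ and $\varrho\in\{r,\lambda_1r,\dots,\lambda_1^{|S|}r\}$ such that
\[
|x-x^0|\le\varrho\,,\qquad \ell_j(x^0)>\lambda\varrho\quad\text{for all }j\notin\ms A(x^0)\,.
\]
\end{lemma}

\begin{proof}
For nonempty $I\subset S$, let $F_I=\{y\in G:I\subset\ms A(y)\}$. If $F_I\ne\varnothing$, Hoffman's bound \cite{H52} gives a constant $C_1$ such that ${\rm dist}(y,F_I)\le C_1\max_{i\in I}\ell_i(y)$ for all $y\in G$. If $F_I=\varnothing$, the affine function $\sum_{i\in I}\ell_i$ is positive on $G$. It attains its infimum on this polyhedron, so it is bounded away from $0$.

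Start from $(x^0,\varrho)=(x,r)$, and set $\lambda_1=1+C_1\lambda$. Suppose that $\ell_j(x^0)\le\lambda\varrho$ for some $j\notin\ms A(x^0)$, and let $I=\ms A(x^0)\cup\{j\}$. If $r_0$ is small, $F_I\neq\varnothing$. Replace $x^0$ by the nearest point of $F_I$, and $\varrho$ by $\lambda_1\varrho$. The bound $|x-x^0|\le\varrho$ is preserved and $\ms A(x^0)$ grows. The procedure ends after at most $|S|$ steps.
\end{proof}

\begin{lemma}\label{lem:walk}
Let $\mu$ range over a bounded set. There exist $\Lambda$ and $m$ such that, for all small $\epsilon$, there is a Markov chain on $G$ which is an $\epsilon$-walk from every starting point.
\end{lemma}

\begin{proof}
For each face $A$, choose $\bs w_A\in\mc C_A$ with $\bs n_i\cdot\bs w_A\ge2$ for $i\in A$. We use Lemma \ref{lem:geo} with $\lambda=3+\max_A|\bs w_A|$. With $A=\ms A(x^0)$, it gives
\begin{equation}\label{eq:in}
\ell_j(x+s\bs w_A)\ge2\varrho\qquad\text{for }j\notin A\,,\ 0\le s\le\varrho\,.
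\end{equation}
Let $\eta$ be uniformly distributed on a centered ellipsoid and have covariance $\Gamma$. Choose $\Lambda_0\ge1$ such that $|\eta|+\epsilon|\mu|\le\Lambda_0$. If $\ell(x)>\Lambda_0\epsilon$, the chain makes the free step $\epsilon\eta+\epsilon^2\mu$. Otherwise, apply Lemma \ref{lem:geo} with $r=2\Lambda_0\epsilon$, and let the chain jump by $\varrho\bs w_A+\epsilon^2\mu$. By \eqref{eq:in}, it lands in $\{\ell>\Lambda_0\epsilon\}$. Conditions (W1) and (W2) hold for $\Lambda$ large, since $|x-x^0|\le\varrho=O(\epsilon)$.

To check (W3), we may assume that $\ell(x)>\Lambda_0\epsilon$ and $k\ge2\Lambda_0$. Apply Lemma \ref{lem:geo} with $r=k\epsilon$, which is allowed if $m(k)\geq k/r_0$. Fix a small $c>0$. With a probability bounded below, a free step lies within $c\epsilon/2$ of $c\epsilon\bs w_A$. Such a step increases each $\ell_i$, $i\in A$, by at least $3c\epsilon/2$. By \eqref{eq:in}, $\lfloor\varrho/(c\epsilon)\rfloor$ consecutive steps of this kind keep the chain in $\{\ell>\Lambda_0\epsilon\}$ and lead it to $\{\ell\ge k\epsilon\}$. Their number is bounded in terms of $k$, which gives (W3).
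\end{proof}

\end{document}
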